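\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{mathtools,amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{asm}[thm]{Assumption}
\newtheorem{oprob}[thm]{Open Problem}
\numberwithin{equation}{section}

\newcommand{\U}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bone}{\mathbf{1}}
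\newcommand{\Null}{\mathsf{Null}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\Seg}{\mathsf{Seg}}
\newcommand{\Gpd}{\mathsf{Gpd}}
\newcommand{\Quot}{\mathsf{Quot}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Real}{\mathsf{Real}}
\newcommand{\Eq}{\mathsf{Eq}}
\newcommand{\Comp}{\mathsf{Comp}}
\newcommand{\Retr}{\mathsf{Retr}}
\newcommand{\Idem}{\mathsf{Idem}}
\newcommand{\QIdem}{\mathsf{QIdem}}
\newcommand{\PIdem}{\mathsf{PIdem}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\pr}{\mathsf{pr}}
\newcommand{\ap}{\mathsf{ap}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\refl}{\mathsf{refl}}
\newcommand{\inl}{\mathsf{inl}}
\newcommand{\fib}{\mathsf{fib}}
\newcommand{\sk}{\mathrm{sk}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\defeq}{\vcentcolon\equiv}
\newcommand{\ct}{\mathbin{\raisebox{0.4ex}{$\centerdot$}}}

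\begin{document}

\title{Semisimplicial groupoids in homotopy type theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study fully coherent groupoids, or higher equivalence relations, in homotopy type theory with only univalence, natural numbers and pushouts.
By a single recursion on $n$ we define a type which, for each numeral $n$, classifies the $n$-dimensional semisimplicial types that satisfy the Segal condition and have invertible edges.
Thus the problem of defining semisimplicial types has a positive solution for groupoids.
We then prove inside type theory that these groupoids are effective: groupoid structures on a type $X$ are equivalent to surjections out of $X$.
In particular, $\infty$-group structures can be defined by operations and coherences, in the same universe as the underlying type.

We also answer Shulman's question of whether coherent structures other than idempotents arise from finitely many coherences by splitting an idempotent.
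Groupoids equipped with a bound on their sectional category do, while $\infty$-groups do not.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

What is an equivalence relation whose values are arbitrary types?
One test of an answer is that it should produce quotients.
Given $R:X\to X\to\U$ with the proposed structure, there should be a surjection $q:X\to Q$ with $R(x,y)\simeq(qx=qy)$, and the structure should carry exactly the same information as this quotient.
When $X$ is a point, $R$ is a single type $G$, and we are asking what must be added to $G$ to make it a loop space.

If the values of $R$ are propositions, the familiar axioms suffice.
In general, transitivity becomes a composition operation, which must be associative; the associator must satisfy a pentagon; and so on.
It is not possible to stop early.

\begin{ex}[Adams]\label{ex:adams}
Fix any finite number of these conditions, and let $p\equiv 2 \pmod 3$ be a sufficiently large prime.
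The $5$-sphere localized at $p$ has a multiplication satisfying the chosen conditions, but it is not a loop space.
(We return to this in \S\ref{sec:not-finite}.)
\end{ex}

Higher category theory packages all the conditions as a \emph{groupoid object}: a simplicial object that satisfies the Segal condition and has invertible edges.
One of the Giraud axioms for an $\infty$-topos says precisely that groupoid objects pass our test \cite[Theorem 6.1.0.6]{htt}.
In homotopy type theory \cite{book}, we can write down the type of $n$-dimensional semisimplicial types for any fixed $n$ and then impose these conditions.
But the expression grows with $n$.
Whether it can be defined as a function of $n:\bN$ is a problem raised by Voevodsky and others in 2012--13; see \cite{buchholtz,altenkirch}.
This has been the obstacle to defining groupoid objects, and hence even to stating the Giraud axiom.

Shulman \cite{idem} met the same difficulty with idempotents.
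One can evade it by declaring a coherent idempotent to \emph{be} a retract, just as one can declare an $\infty$-group to be a pointed connected type \cite{bdr}.
He pointed out two defects of such a definition: it contains the object that we wanted to construct, and it lies in a higher universe.
For idempotents he found a definition with neither defect, by splitting an idempotent on a type of finitely coherent ones, and he asked what other structures can be obtained in that way.
The corresponding problem for equivalence relations was raised by Rijke \cite{rijke-thesis}.

We solve that problem, without changing the type theory.
\begin{enumerate}
\item By recursion on $n:\bN$ we define types $\Gpd_n(X)$.
For each numeral $n\ge 2$, in every $\infty$-topos, $\Gpd_n(X)$ classifies exactly the $n$-dimensional semisimplicial groupoids with vertices $X$ (Theorem~\ref{thm:semisimplicial}).
\item We prove internally that the limit $\Gpd_\infty(X)$ is equivalent to the type of surjections out of $X$ (Theorem~\ref{thm:effective}).
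The type of groupoid structures on a given relation lies in the same universe as the relation.
It follows that $\infty$-groups have an algebraic definition, and that the universe is equivalent to the type of complete groupoids.
\item We give infinitely many positive answers to Shulman's question.
For each $n$, groupoids equipped with a witness that the quotient map has sectional category less than $n$ are obtained from finite data by splitting an idempotent (Theorem~\ref{thm:finite}).
The case $n=1$ is that of idempotents.
For $\infty$-groups the answer is negative (Theorem~\ref{thm:not-finite}).
\end{enumerate}

The idea is never to write down the boundary of a simplex.
In a groupoid, the $(n+1)$-simplices with first vertex $x$ form a \emph{locally constant} family over the $n$-simplices.
By descent, they are therefore described by a family of types on the geometric realization of the $n$-skeleton.
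Conversely, this family tells us which cells to attach to obtain the realization of the $(n+1)$-skeleton.
A bounded amount of information about these realizations is enough to pass from one dimension to the next, and so ordinary recursion applies.

Describing associativity by extending a bundle over successive projective spaces goes back to Stasheff \cite{stasheff}.
In type theory, the closest earlier work is Rijke's join construction \cite{join} and the coinductive notion of equivalence relation that Boulier, Rijke and Tabareau \cite{brt} proposed on its basis.
The plan of alternately enlarging a partial quotient and extending the relation over it should be credited to these sources, and the auxiliary tower of \S\ref{sec:finite} is particularly close to them.
We know of no earlier identification of the stages of such a tower with semisimplicial types, nor of a proof that its limit is equivalent to the type of quotients.
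Other work treats fixed low dimensions \cite{ck}, or the stable range, where no coherence data are needed \cite{warn}, or extends the type theory \cite{2ltt,afs,dtt}.
Our method uses invertibility in an essential way, and we do not define arbitrary semisimplicial types.

The paper is organized as follows.
After fixing notation in \S\ref{sec:notation}, we describe quotients as relations in \S\ref{sec:relations}, and we define the tower in \S\ref{sec:tower}.
The next two sections contain the main results: \S\ref{sec:semisimplicial} identifies the stages of the tower, and \S\ref{sec:effective} identifies its limit.
Finite coherence is the subject of \S\S\ref{sec:finite}--\ref{sec:not-finite}.
In \S\ref{sec:embeddings} we record short answers to two more questions from \cite{idem}, and \S\ref{sec:conclusions} lists some open problems.
Sections~\ref{sec:semisimplicial} and~\ref{sec:not-finite} are about models; the rest is informal type theory in the style of \cite{book}.
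The proofs have not been checked by computer.

\section{Notation and background}
\label{sec:notation}

\begin{asm}
We work in the type theory of \cite{book}, with univalent universes $\U:\U':\U''$ closed under pushouts.
Pushouts compute judgmentally on point constructors.
We use no choice, excluded middle or resizing.
\end{asm}

Truncations and sequential colimits can be built from pushouts \cite{join}.
A type is \textbf{small} if it is equivalent to one in $\U$.
By univalence the witness of smallness is unique, so a family of small types can always be replaced by a family in $\U$.
A \textbf{singleton} is a type of the form $\sum_{a}(a=a_0)$, or its mirror image; singletons are contractible.

The limit of a tower of maps $p_n:A_{n+1}\to A_n$ is
\[ \textstyle \lim_n A_n\defeq\sum_{a:\prod_n A_n}\prod_n (p_n(a_{n+1})=a_n). \]
Limits commute with $\Sigma$-types, $\Pi$-types and identity types, and a limit of small or contractible types is small or contractible, respectively.
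When working with an element of a limit, we suppress transport along its second component.

For $k:T\to Z$, the type of \textbf{null-homotopies} of $k$ is
\[ \textstyle \Null(k)\defeq\sum_{z:Z}\prod_{t:T}(z=k(t)). \]
We call $z$ the \textbf{apex}.
Maps $f:Z\to Z'$ and $j:T'\to T$ induce $f_*:\Null(k)\to\Null(fk)$ and $j^*:\Null(k)\to\Null(kj)$.
These commute, and we use the same notation for their action on identifications.

\begin{lemma}\label{lem:null}\leavevmode
\begin{enumerate}
\item $\Null(k)$ is contractible if $T$ is contractible, if $Z$ is contractible, or if $T$ is $j$-connected and $Z$ is a $j$-type.
\item If $T$ is the colimit of $T_0\to T_1\to\cdots$, then $\Null(k)\simeq\lim_n\Null(k|_{T_n})$.
\item A sequential colimit, or a limit of a tower, is contractible if all the maps in the diagram are equipped with null-homotopies.
\end{enumerate}
\end{lemma}
\begin{proof}
The type $\Null(k)$ is the fiber over $k$ of the diagonal $Z\to(T\to Z)$.
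This gives (1), since the diagonal is an equivalence in each case, and (2), since limits commute with fibers.
For (3) we may assume the maps are constant.
The limit is then a product of singletons.
The colimit is inhabited, and a sequential colimit of weakly constant maps is a proposition \cite{kraus}.
\end{proof}

\section{Relations that are quotients}
\label{sec:relations}

Fix $X:\U$, and let $\PP\defeq(X\to\U)$.
By univalence, $(P=_\PP P')\simeq\prod_x(P(x)\simeq P'(x))$, so the identity types of $\PP$ are small.
The type we want to describe is
\[ \textstyle \Quot(X)\defeq\sum_{Q:\U}\sum_{q:X\to Q}\ \text{($q$ is surjective)}. \]
We will approximate a quotient by types that are merely related to $X$.

\begin{defn}
A \textbf{relation} $\bB$ is a type $B:\U$ with a map $E:B\to\PP$.
Its \textbf{total space} at $x:X$ is $T_\bB(x)\defeq\sum_{b:B}E(b)(x)$, with projection $\pr:T_\bB(x)\to B$.
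It is \textbf{entire} if $\sum_x E(b)(x)$ is merely inhabited for each $b$, and \textbf{effective} if it is entire and each $T_\bB(x)$ is contractible.

A \textbf{morphism} $\bB\to\bC$ is a map $g:B\to C$ with an identification of $E_C\circ g$ and $E_B$.
Thus the type of morphisms is $\Hom(\bB,\bC)\simeq\prod_{b}\sum_{c}(E_C(c)=E_B(b))$.
A morphism induces maps $T(g):T_\bB(x)\to T_\bC(x)$ with $\pr\circ T(g)\equiv g\circ\pr$.
\end{defn}

\begin{lemma}\label{lem:effective}\leavevmode
\begin{enumerate}
\item $\Quot(X)$ is equivalent to the type of effective relations, with $(Q,q)$ corresponding to $E(z)(x)\defeq(qx=z)$.
\item Every morphism between effective relations is an equivalence.
Hence, if $\bB$ is effective, then $\sum_{\bQ:\Quot(X)}\Hom(\bB,\bQ)$ is contractible.
\end{enumerate}
\end{lemma}
\begin{proof}
By univalence, a family on $Q$ with contractible total space is the same as a point of $Q$.
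Applying this for each $x$ gives $q$, and being entire is then surjectivity.
This proves (1).

A morphism $g:(Q,q)\to(Q',q')$ provides equivalences $(qx=z)\simeq(q'x=gz)$.
The image of $\refl$ identifies $q'$ with $gq$, and by path induction the equivalences then become $\ap_g$.
Since $q$ is surjective, $g$ is an embedding; since $q'$ is surjective, so is $g$.
Thus $g$ is an equivalence, and by univalence the type in (2) is a singleton.
\end{proof}

From now on we identify quotients with effective relations.
They can be produced in two ways.

\begin{lemma}\label{lem:colim}
Let $\bB_0\to\bB_1\to\cdots$ be morphisms of entire relations.
The colimit of the types $B_n$ carries an entire relation $\bB_\infty$, with $T_{\bB_\infty}(x)$ the colimit of the $T_{\bB_n}(x)$ and with
$\Hom(\bB_\infty,\bC)\simeq\lim_n\Hom(\bB_n,\bC)$.
It is effective if for each $x$ there merely exists a sequence of null-homotopies of the maps $T_{\bB_n}(x)\to T_{\bB_{n+1}}(x)$.
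\end{lemma}
\begin{proof}
The maps $E_n$ form a cocone, which defines $E_\infty$.
Each point of the colimit merely comes from some $B_n$, so $\bB_\infty$ is entire.
The two formulas are the flattening lemma \cite[\S6.12]{book} and the dependent universal property of the colimit.
The last claim follows from Lemma~\ref{lem:null}(3).
\end{proof}

\begin{lemma}\label{lem:lim}
Let $f:\bB\to\bB$ be an endomorphism of an entire relation such that each $T(f)$ is null-homotopic.
Let $L$ be the limit of $\cdots\to B\xrightarrow{f}B$, with $0$th projection $\pi:L\to B$.
Then $(L,E\circ\pi)$ is effective.
\end{lemma}
\begin{proof}
It is entire because $\bB$ is.
The map $T(f)$ acts by equivalences on the fibers $E(b)(x)$, so a compatible sequence in $T_\bB(x)$ lying over a point of $L$ is uniquely determined by its $0$th term.
Hence the total space of $(L,E\circ\pi)$ at $x$ is the limit of the tower of maps $T(f)$, which is contractible by Lemma~\ref{lem:null}(3).
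\end{proof}

\section{A tower of coherence data}
\label{sec:tower}

Here is the information that we carry from one dimension to the next.

\begin{defn}
A \textbf{stage} $\sigma$ consists of a relation $\bB=(B,E)$, a type $B':\U$, a map $i:B'\to B$, and for each $x:X$ a null-homotopy
\[ h_x:\Null\bigl(\pr\circ\iota:T'(x)\to B\bigr). \]
Here $T(x)\defeq T_\bB(x)$ and $T'(x)\defeq\sum_{b':B'}E(ib')(x)$, and $\iota:T'(x)\to T(x)$ is induced by $i$.
\end{defn}

One should think of $B'$ and $B$ as the realizations of two consecutive skeleta.
Then $T'(x)$ is built from the simplices of $B'$ together with a way of adjoining $x$ as a new first vertex.
The resulting simplex lies in $B$, and $h_x$ slides along it to $x$.
To obtain the next skeleton, we freely extend $h_x$ from $T'(x)$ to $T(x)$.

Given a stage, let $K(x)$ be the cofiber of $\iota$, that is, the pushout of $\bone\leftarrow T'(x)\to T(x)$.
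The maps $\pr$ and $h_x$ define $k_x:K(x)\to B$.
Let $B^+$ be the pushout
\begin{equation}\label{eq:plus}
\vcenter{\xymatrix{
\sum_{x:X}K(x)\ar[r]\ar[d]_{k} & X\ar[d]^{\inl}\\
B\ar[r]_{i^+} & B^+.}}
\end{equation}
Restricting its gluing paths to $T(x)$ gives $h^+_x:\Null(i^+\circ\pr:T(x)\to B^+)$, with apex $\inl(x)$.

\begin{lemma}\label{lem:plus}
There are identifications $\theta_x:\iota^*h^+_x=i^+_*h_x$ with the following property.
For any $f:B\to Z$, the assignment $f^+\mapsto(f^+_*h^+_x,\,f^+_*\theta_x)_{x:X}$ is an equivalence from the type of extensions of $f$ along $i^+$ to
\[ \textstyle\prod_{x:X}\sum_{\alpha:\Null(f\circ\pr)}(\iota^*\alpha=f_*h_x). \]
\end{lemma}
\begin{proof}
By \eqref{eq:plus}, the type of extensions is $\prod_x\Null(fk_x)$.
Write $h_x=(a,\eta)$.
By the universal property of $K(x)$, a null-homotopy of $fk_x$ consists of an apex $z$, paths $\beta(t):z=f(\pr\,t)$ for $t:T(x)$, a path $p:z=f(a)$, and identifications $p\ct\ap_f(\eta(t'))=\beta(\iota t')$ for $t':T'(x)$.
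The last two items together are an identification of $\iota^*(z,\beta)$ with $f_*h_x$.
This description is natural in $Z$, and we obtain $\theta$ by applying it to the identity of $B^+$.
\end{proof}

\begin{defn}
A \textbf{coherence datum} for $\sigma$ is an extension of $E$ to $B^+$.
Precisely, we put
\[ \textstyle\Coh(\sigma)\defeq\prod_{x:X}\Null(E\circ k_x). \]
An element $\gamma$ defines $E^\gamma:B^+\to\PP$ with $E^\gamma\circ i^+\equiv E$.
The \textbf{next stage} $\sigma^\gamma$ consists of the relation $(B^+,E^\gamma)$, the map $i^+:B\to B^+$, and the null-homotopies $h^+_x$.
\end{defn}

\begin{defn}\label{def:seg}
For $n\ge1$ we define a type $\Seg_n(X)$ and a stage $\sigma(t)$ for each $t:\Seg_n(X)$.
Let $\Seg_1(X)\defeq(X\to X\to\U)$.
The stage $\sigma(R)$ has $B\defeq X$ and $E(y)(x)\defeq R(x,y)$, with $B'$ empty and with $h_x$ having apex $x$.
Then let
\[ \textstyle\Seg_{n+1}(X)\defeq\sum_{t:\Seg_n(X)}\Coh(\sigma(t)),\qquad \sigma(t,\gamma)\defeq\sigma(t)^\gamma. \]
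Finally, let $\Seg_\infty(X)\defeq\lim_n\Seg_n(X)$.
We write $\Seg_n(X,R)$ for the fiber over $R:\Seg_1(X)$.
\end{defn}

This is an ordinary recursion on $\bN$, with values in the fixed type $\sum_{S:\U'}(S\to\mathsf{Stage})$, where $\mathsf{Stage}$ is the type of stages.

\begin{ex}\label{ex:low}
By Lemma~\ref{lem:plus}, a coherence datum for $\sigma(R)$ assigns to each $w:R(x,y)$ an identification $E(x)=E(y)$.
This is a family of equivalences $R(v,x)\simeq R(v,y)$, which we write $u\mapsto u\cdot w$ and call \textbf{composition}.

The type $B^+$ is the realization of the graph $R$.
By flattening, the new total space at $x$ is the realization of a graph with vertices $(y,u)$, for $u:R(x,y)$, and with an edge from $(y,u)$ to $(z,u\cdot w)$ for each $w:R(y,z)$.
The next datum extends composition over these edges, so it is an associator $(s\cdot u)\cdot w=s\cdot(u\cdot w)$.
\end{ex}

\begin{defn}
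For $2\le n\le\infty$, an element of $\Seg_n(X)$ is a \textbf{groupoid} if
\begin{enumerate}
\item[(G1)] $R(x,x)$ is merely inhabited for each $x$, and
\item[(G2)] for each $u:R(v,x)$ and each $y$, the map $R(x,y)\to R(v,y)$ given by $w\mapsto u\cdot w$ is an equivalence.
\end{enumerate}
Both conditions are propositions.
We write $\Gpd_n(X)$ and $\Gpd_n(X,R)$ for the resulting subtypes.
\end{defn}

Units and inverses are not part of the data; they will turn out to exist uniquely.

\begin{prop}\label{prop:small}
Let $R:X\to X\to\U$.
\begin{enumerate}
\item The types $\Seg_n(X,R)$ and $\Gpd_n(X,R)$ are small, including for $n=\infty$.
\item For $t:\Seg_n(X)$, the map $i$ of $\sigma(t)$ is $(n-3)$-connected, and each $K(x)$ is $(n-2)$-connected.
\item If the values of $R$ are $m$-types, where $m\ge-1$, then $\Gpd_\infty(X,R)\simeq\Gpd_{m+3}(X,R)$.
\end{enumerate}
\end{prop}
\begin{proof}
The type $K(x)$ has a base point $*$.
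So for $f:K(x)\to\PP$, the type $\Null(f)$ is equivalent to the type of $\beta:\prod_{\kappa}(f(*)=f(\kappa))$ equipped with $\beta(*)=\refl$.
This is small, and (1) follows by induction.

We prove (2) by induction; for $n=1$, every map is $(-2)$-connected.
If $i$ is $(n-3)$-connected, then so are its pullback $\iota$ and the pushout $\bone\to K(x)$ of $\iota$.
Hence $K(x)$ is $(n-2)$-connected.
Thus the top map of \eqref{eq:plus} is $(n-2)$-connected, and so is $i^+$.

In particular, the composite $X\to B$ is surjective at every stage.
In (3), $E$ therefore takes values in the subtype of $\PP$ consisting of families of $m$-types, which is an $(m+1)$-type.
As $K(x)$ is inhabited, null-homotopies of $Ek_x$ may be formed in this subtype.
By Lemma~\ref{lem:null}(1), $\Coh(\sigma(t))$ is then contractible for $n\ge m+3$.
\end{proof}

\section{The tower is semisimplicial}
\label{sec:semisimplicial}

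We now show that Definition~\ref{def:seg} produces the expected coherence data in every dimension.
Since the types with which we are comparing it are given one numeral at a time, this is a statement about models.

Let $\EE$ be an $\infty$-topos, and let $\U$ be an object classifier \cite[\S6.1.6]{htt} closed under the constructions we have used.
We call the maps it classifies small.
The definitions of \S\ref{sec:tower} involve only universal properties, so they can be read in $\EE$; see \cite{strict} for the interpretation of the syntax.
For a small object $X$, maps $B\to\PP$ correspond to small maps $T\to B\times X$.

Let $\DD_n$ be the category of the ordinals $[0],\dots,[n]$ and monotone injections.
An \textbf{$n$-dimensional semisimplicial object} is a functor $Y:\DD_n\op\to\EE$.
We always take $Y$ to have small values and to come with an identification $Y_0=X$.
It is \textbf{Segal} if the maps $Y_m\to Y_1\times_X\cdots\times_XY_1$ are equivalences for $2\le m\le n$.
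For $n\ge2$ it then has a composition.
It is \textbf{right-invertible} if $u\mapsto u\cdot w$ is an equivalence for each edge $w$; that is, if $(d_0,d_1)$ identifies $Y_2$ with the object of pairs of edges with a common target.
This is no condition if $n=1$.
It is a \textbf{semisimplicial groupoid} if it is Segal and right-invertible and satisfies (G1) and (G2).

\begin{thm}\label{thm:semisimplicial}
For each $1\le n\le\infty$, the object $\Seg_n(X)$ classifies the Segal, right-invertible $n$-dimensional semisimplicial objects with vertices $X$.
The projections of the tower correspond to restriction.
For $n\ge2$, the subobject $\Gpd_n(X)$ classifies the semisimplicial groupoids.
\end{thm}
\begin{proof}
Every construction below is natural and stable under pullback to slices of $\EE$, so it is enough to consider global elements.
It also suffices to treat finite $n$.

Write $\sk_kY$ for the semisimplicial object that agrees with $Y$ up to dimension $k$ and is empty above it.
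Write $\|{-}\|$ for the colimit of a semisimplicial object, and put $\|Y\|_k\defeq\|\sk_kY\|$, which is the colimit of $Y$ over $\DD_k\op$.
Let $DY$ be the d\'ecalage obtained by adjoining a new first vertex, so that $(DY)_k=Y_{k+1}$.
Deleting and retaining this vertex give natural maps $d_0:DY\to Y$ and $DY\to X$, where $X$ is regarded as a constant diagram.

\emph{Step 1: $Y$ is Segal and right-invertible if and only if $d_0:DY\to Y$ is a cartesian transformation on $\DD_{n-1}\op$.}
We call such a $Y$ cartesian.
The naturality squares at the inclusions $\{0\}\subset[k]$ are pullbacks exactly when $Y$ is Segal, by induction on $k$.
The square at $\{1\}\subset[1]$ is a pullback exactly when $Y$ is right-invertible.
Given these, the pasting law for pullbacks, applied to $\{0\}\subset\{0,j\}\subset[k]$ and then to $\{j\}\subset\{0,j\}\subset[k]$, shows that the square at each vertex $\{j\}\subset[k]$ is a pullback.
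One more application deals with an arbitrary injection.

By descent \cite[Theorem 6.1.3.9]{htt}, cartesian transformations into a diagram are equivalent to objects over its colimit.
A cartesian $Y$ therefore determines a map
\[ E:\|Y\|_{n-1}\to\PP, \]
classifying $\|DY\|_{n-1}\to\|Y\|_{n-1}\times X$.
Its restriction to $\|Y\|_k$ classifies $\|DY\|_k$.

\emph{Step 2: for cartesian $Y$, the space of cartesian extensions of $Y$ to $\DD_{n+1}\op$ is equivalent to the space of extensions of $E$ to $\|Y\|_n$.}
For a semisimplicial set $A$, let $Y(A)$ be the limit of $Y$ over the simplices of $A$.
An extension of $Y$ to dimension $n+1$ is an object over the matching object $Y(\partial\Delta^{n+1})$.
Likewise, an extension of the map $DY\to Y\times X$ from dimension $n-1$ to dimension $n$ is an object over the relative matching object
\[ Y_n\times_{Y(\partial\Delta^n)}\bigl(X\times_{X^{\partial\Delta^n}}(DY)(\partial\Delta^n)\bigr). \]
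The factor in parentheses is $Y(\Delta^0\star\partial\Delta^n)$, where $\star$ is the join.
Since $\partial\Delta^{n+1}$ is the union of $\Delta^n$ and $\Delta^0\star\partial\Delta^n$ along $\partial\Delta^n$, the two matching objects agree.
Thus d\'ecalage is an equivalence between the two spaces of extensions.
Restricting to the cartesian ones and applying descent on $\DD_n\op$ proves the claim.

\emph{Step 3: the skeleta satisfy the recursion \eqref{eq:plus}.}
For a semisimplicial \emph{set} $Y$ and $k\ge-1$, let $C_kY$ be the disjoint union, over the vertices $x$, of the cones on the parts of $\sk_kDY$ lying over $x$.
Explicitly,
\[ (C_kY)_m=(\sk_{k+1}Y)_m\sqcup(\sk_kDY)_m. \]
The second summand is the base of the cone.
The first consists of the simplices that contain an apex; their faces $d_j$ for $j\ge1$ are those of $Y$, while their face $d_0$ is the identity $Y_m=(DY)_{m-1}$ into the base.
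The first vertex defines a map from $C_kY$ to the constant diagram $Y_0$, extending the one on $DY$.
It induces an equivalence $\|C_kY\|\simeq Y_0$, because cones are contractible.

There is also a map $C_kY\to\sk_{k+1}Y$, given by the identity on the first summand and by $d_0$ on the second.
For $k\ge0$ these maps form a square
\begin{equation}\label{eq:cone}
\vcenter{\xymatrix{
\sk_kDY\sqcup_{\sk_{k-1}DY}C_{k-1}Y\ar[r]\ar[d] & C_kY\ar[d]\\
\sk_kY\ar[r] & \sk_{k+1}Y.}}
\end{equation}
Both horizontal maps are injective, and each misses exactly one copy of $Y_{k+1}$, in dimension $k+1$.
So \eqref{eq:cone} is a homotopy pushout.

In each dimension, all these functors of $Y$ are finite coproducts of evaluation functors.
They and the natural maps between them therefore extend to semisimplicial objects of $\EE$, by the coend $F(Y)=\int^mY_m\otimes F(\Delta^m)$.
The equivalence $\|C_kY\|\simeq X$ and the pushout \eqref{eq:cone} hold in $\EE$, because they hold for every $\Delta^m$.

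Now let $Y$ be cartesian and $n$-dimensional.
We define a stage $\sigma(Y)$ by taking $B\defeq\|Y\|_{n-1}$ and $B'\defeq\|Y\|_{n-2}$, with $E$ as in Step 1.
Then $\sum_xT(x)=\|DY\|_{n-1}$ and $\sum_xT'(x)=\|DY\|_{n-2}$.
For $h$ we take the factorization of $\sum_xT'(x)\to B$ through $\|C_{n-2}Y\|\simeq X$.

Take the colimit of \eqref{eq:cone} with $k=n-1$.
Its upper left corner is the pushout of $\sum_xT(x)$ and $X$ along $\sum_xT'(x)$, which is $\sum_xK(x)$, and its left map is the map given by the $k_x$.
Its top row lies over $X$, so its top map is the projection to $X$.
Thus it is the square \eqref{eq:plus}.
This identifies $B^+$ with $\|Y\|_n$, and $h^+$ with the factorization through $\|C_{n-1}Y\|$.

\emph{Step 4: induction.}
By Steps 2 and 3, the space of cartesian extensions $\widetilde Y$ of $Y$ is $\Coh(\sigma(Y))$, naturally in $Y$.
Moreover, if $\widetilde Y$ corresponds to $\gamma$, then $\sigma(\widetilde Y)\simeq\sigma(Y)^\gamma$, again naturally.
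So the spaces of cartesian objects, with their maps to the space of stages, satisfy the recursion of Definition~\ref{def:seg}.
They also have the same initial term, since a $1$-dimensional $Y$ is just a small map $Y_1\to X\times X$.
This proves the first two claims.

Finally, transport in $E$ along an edge $w$ of $\|Y\|_1$ is composition with $w$ in $Y$.
So (G1) and (G2) have the same meaning on both sides.
\end{proof}

\section{All groupoids are effective}
\label{sec:effective}

We return to type theory.
An element of $\Seg_\infty(X)$ gives stages $\sigma_0,\sigma_1,\dots$ and a sequence of relations $\bB_0\to\bB_1\to\cdots$ with $B_0=X$.
Write $T_n(x)$ for their total spaces and $\bB_\infty$ for their colimit.
The stage $\sigma_{n+1}$ contains null-homotopies $h^{n+1}_x$ of the maps $T_n(x)\to B_{n+1}$.

\begin{lemma}\label{lem:quotient}
For an element of $\Gpd_\infty(X)$, the relation $\bB_\infty$ is effective.
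\end{lemma}
\begin{proof}
The maps $X\to B_n$ are surjective by Proposition~\ref{prop:small}(2), so each $\bB_n$ is entire by (G1).
We apply Lemma~\ref{lem:colim}.
Fix $x$; since we are proving a proposition, we may assume given $u:R(x,x)$.

Using the identifications $\theta$ of Lemma~\ref{lem:plus}, we can take the apex of each $h^{n+1}_x$ to be the image of $x$.
The restriction of $h^{n+1}_x$ to $T_0(x)$ is then the image of $h^1_x$.
For $(b,w):T_n(x)$, let $u\cdot w:E_n(b)(x)$ be the transport of $u$ along the path $h^{n+1}_x(b,w)$.
When $b$ comes from $X$, this agrees with the composition of Example~\ref{ex:low}.
By (G2) and the surjectivity of $X\to B_n$, the map $w\mapsto u\cdot w$ is therefore an equivalence for every $b$.
Hence
\[ \lambda:T_n(x)\to T_n(x),\qquad\lambda(b,w)\defeq(b,u\cdot w) \]
is an equivalence.

By the definition of $u\cdot w$, the path $h^{n+1}_x(b,w)$ lifts to a path in $T_{n+1}(x)$ from $(x,u)$ to the image of $\lambda(b,w)$.
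These lifts form a null-homotopy of the composite of $\lambda$ with $T_n(x)\to T_{n+1}(x)$.
Precomposing with $\lambda^{-1}$ gives the required null-homotopy, for every $n$.
\end{proof}

So every groupoid has a quotient.
To see that no information is lost, we will not compute round trips.
Instead we define what it means for a tower and a quotient to correspond, and show that each determines the other.

Let $\bQ=(Q,q)$ be effective, and let $g:\bB\to\bQ$ be a morphism.
The projection $T_\bQ(x)\to Q$ has a unique null-homotopy, since its domain is contractible.
Restricting this along $T(g)$ gives
\[ c_x(g):\Null\bigl(g\circ\pr:T_\bB(x)\to Q\bigr). \]
Concretely, $c_x(g)$ has apex $qx$ and sends $(b,u)$ to the path $qx=gb$ that corresponds to $u$.

\begin{defn}
A \textbf{realization} of a stage $\sigma$ in $\bQ$ is a morphism $g:\bB\to\bQ$ together with identifications $\kappa_x:g_*h_x=\iota^*c_x(g)$.
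We write $\Real(\sigma,\bQ)$ for the type of these.
\end{defn}

Suppose that $(g^+,\kappa^+)$ realizes $\sigma^\gamma$, and let $g\defeq g^+\circ i^+$.
The restriction of $c_x(g^+)$ to $T(x)$ is $c_x(g)$, so $\kappa^+_x$ has type $g^+_*h^+_x=c_x(g)$.
We define the \textbf{restriction} of $(g^+,\kappa^+)$ to be the realization $(g,\kappa)$ of $\sigma$ with
\begin{equation}\label{eq:restrict}
\kappa_x\defeq(g^+_*\theta_x)^{-1}\ct\iota^*\kappa^+_x.
\end{equation}

\begin{lemma}\label{lem:unique}
For every quotient $\bQ$ and every $n\ge1$, the type $\sum_{t:\Seg_n(X)}\Real(\sigma(t),\bQ)$ is contractible.
\end{lemma}
\begin{proof}
For $n=1$, the data are a map $g:X\to Q$, a map $E:X\to\PP$ identified with $E_Q\circ g$, and paths $\kappa_x:gx=qx$.
These form two singletons.

For the inductive step, fix a realization $(g,\kappa)$ of $\sigma$.
We must show that the type of pairs consisting of $\gamma:\Coh(\sigma)$ and a realization of $\sigma^\gamma$ restricting to $(g,\kappa)$ is contractible.
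First choose the underlying map $g^+:B^+\to Q$, extending $g$.
Then $\gamma$ is an extension $E^\gamma$ of $E$, and making $g^+$ into a morphism that extends $g$ means identifying this extension with $E_Q\circ g^+$.
Together these form a singleton, which we discard.

By Lemma~\ref{lem:plus}, the choice of $g^+$ amounts to giving, for each $x$,
\[ \alpha_x:\Null(g\circ\pr)\qquad\text{and}\qquad p_x:\iota^*\alpha_x=g_*h_x. \]
By \eqref{eq:restrict}, the remaining data are
\[ \kappa^+_x:\alpha_x=c_x(g)\qquad\text{and an identification}\qquad p_x^{-1}\ct\iota^*\kappa^+_x=\kappa_x. \]
The pair $(\alpha_x,\kappa^+_x)$ ranges over a singleton.
Once it has been contracted away, so does $p_x$ together with the last identification.
\end{proof}

\begin{thm}\label{thm:effective}
For every $X:\U$ there is an equivalence
\[ \Gpd_\infty(X)\simeq\Quot(X). \]
Under it, the relation underlying the groupoid that corresponds to $(Q,q)$ is $R(x,y)\simeq(qx=qy)$.
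\end{thm}
\begin{proof}
Consider the type
\[ \textstyle W\defeq\sum_{t:\Seg_\infty(X)}\ \sum_{\bQ:\Quot(X)}\ \lim_n\Real(\sigma_n,\bQ), \]
where the $\sigma_n$ are the stages of $t$.
Its fiber over $\bQ$ is the limit of the contractible types of Lemma~\ref{lem:unique}.
Hence the projection $W\to\Quot(X)$ is an equivalence.

For an element of $W$, the realization of $\sigma_0$ identifies $R(x,y)$ with $(qx=qy)$.
The realization of $\sigma_1$ says that the path $h^1_x(y,w)$ is sent to $w$.
Composition is transport along this path, so it is concatenation of paths in $Q$.
Thus (G1) and (G2) hold, and the first projection is a map $W\to\Gpd_\infty(X)$.
It remains to show that its fibers are contractible.

Fix a groupoid $t$.
By Lemma~\ref{lem:colim}, an element of $\lim_n\Real(\sigma_n,\bQ)$ consists of a morphism $g:\bB_\infty\to\bQ$, with restrictions $g_n:\bB_n\to\bQ$, and for each $x$ a compatible sequence of identifications
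\[ \kappa^{n+1}_x:(g_{n+1})_*h^{n+1}_x=c_x(g_n). \]
(We may drop the initial term of a tower without changing its limit.)
As $n$ varies, the left sides are compatible by means of the $\theta$'s, and the right sides are compatible by their definition.
So they define two points of
\[ \lim_n\Null\bigl(T_n(x)\to Q\bigr)\;\simeq\;\Null\bigl(T_{\bB_\infty}(x)\to Q\bigr), \]
where the equivalence is Lemma~\ref{lem:null}(2).
By \eqref{eq:restrict}, a compatible sequence of $\kappa$'s is exactly an identification of these two points.
But $T_{\bB_\infty}(x)$ is contractible by Lemma~\ref{lem:quotient}.
Hence so is the displayed type, and so are its identity types.

The fiber of $W$ over $t$ is therefore $\sum_{\bQ}\Hom(\bB_\infty,\bQ)$.
This is contractible by Lemmas~\ref{lem:quotient} and~\ref{lem:effective}(2).
\end{proof}

Together with Theorem~\ref{thm:semisimplicial}, this is the Giraud axiom, stated and proved in type theory.
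In an $\infty$-topos it also shows that a semisimplicial groupoid has essentially unique degeneracies; for spaces, this is a case of a theorem of Harpaz \cite{harpaz}.

Taking $X\defeq\bone$, we may define an \textbf{$\infty$-group structure} on $G:\U$ to be an element of $\Gpd_\infty(\bone,G)$.

\begin{corollary}\label{cor:groups}
For $G:\U$, the type of $\infty$-group structures on $G$ is equivalent to the type of pointed connected $Q:\U$ equipped with an equivalence $G\simeq\Omega Q$.
In particular, the latter type is small.
For pointed $G$, so are the type of $(k-1)$-connected $k$-fold deloopings of $G$ and the type of connective spectra with $0$th type $G$.
\end{corollary}
\begin{proof}
Take fibers over $G$ in Theorem~\ref{thm:effective}, and use Proposition~\ref{prop:small}(1).
Requiring the equivalence to be pointed adds a small type of data.
Iterating gives the claim for $k$-fold deloopings, and the type of spectra is their limit.
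\end{proof}

Call a groupoid \textbf{complete} if $\sum_yR(x,y)$ is contractible for each $x$, as in \cite{ck}.
The next statement is a counterpart of the theorem of Allioux, Finster and Sozeau \cite{afs} that types are internal $\infty$-groupoids, which was proved in an extension of type theory.

\begin{corollary}
The universe $\U$ is equivalent to the type of pairs consisting of $X:\U$ and a complete element of $\Gpd_\infty(X)$.
\end{corollary}
\begin{proof}
The groupoid of $(Q,q)$ is complete if and only if each $\sum_y(qx=qy)$ is contractible.
Since $q$ is surjective, this says that $q$ is an equivalence.
The type of such $(Q,q)$ is a singleton.
\end{proof}

\section{Some groupoids that come from finite coherence}
\label{sec:finite}

A retract of $X$ is a quotient $q:X\to Q$ equipped with a section.
More generally, for $n\ge1$ we can ask for a section of the $n$-fold fiberwise join of $q$:
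\[ \textstyle\Retr_n(X)\defeq\sum_{Q:\U}\sum_{q:X\to Q}\prod_{z:Q}\fib_q(z)^{*n}. \]
Such a $q$ is automatically surjective.
So by Theorem~\ref{thm:effective}, an element of $\Retr_n(X)$ is a fully coherent groupoid with an additional section.
Classically, this section exists when $q$ has sectional category less than $n$ \cite{schwarz}.
For $X=\bone$, this means that the delooping $Q$ has Lusternik--Schnirelmann category less than $n$.
For $n=1$ we have the type $\Retr(X)$, which is equivalent to the type $\Idem(X)$ of coherent idempotents \cite[\S9]{idem}.

We will show that $\Retr_n(X)$ is a retract of a type of finitely coherent structures.
For this it is convenient to use a second tower, in which units are part of the data.

Given a relation $\bB$, let $B^\sharp$ be the pushout of $X\leftarrow\sum_xT_\bB(x)\to B$.
Extensions of $f:B\to Z$ to $B^\sharp$ correspond to elements of $\prod_x\Null(f\circ\pr)$.
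A \textbf{unital coherence datum} for $\bB$ is an extension $E^\sharp$ of $E$, together with a \textbf{unit} for it.
A unit consists of elements $\nu_x:E^\sharp(\inl\,x)(x)$ and, for each $(b,u):T_\bB(x)$, an identification of $u$ with the transport of $\nu_x$ along the gluing path from $\inl(x)$ to $b$.
Such a datum $\gamma$ gives a relation $\bB^\gamma\defeq(B^\sharp,E^\sharp)$ and a morphism $j:\bB\to\bB^\gamma$.
The unit is a null-homotopy of each $T(j)$, with apex $(\inl\,x,\nu_x)$.
If $\bB$ is entire, then so is $\bB^\gamma$.

We define types $\Eq_n(X)$, and relations $\bJ(t)$ for $t:\Eq_n(X)$, as follows.
The type $\Eq_0(X)$ is $\bone$, and its relation has empty underlying type.
An element of $\Eq_{n+1}(X)$ is a pair $(t,\gamma)$, where $t:\Eq_n(X)$ and $\gamma$ is a unital coherence datum for $\bJ(t)$; and $\bJ(t,\gamma)\defeq\bJ(t)^\gamma$.
Thus $\Eq_1(X)$ is the type of reflexive relations, and $\Eq_2(X)$ adds a unital, right-invertible composition.

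\begin{lemma}\label{lem:join}
Let $\bQ=(Q,q)$ be effective.
\begin{enumerate}
\item For any $g:\bB\to\bQ$, the type of unital coherence data $\gamma$ with an extension of $g$ to a morphism $\bB^\gamma\to\bQ$ is contractible.
\item The type $\sum_{t:\Eq_n(X)}\Hom(\bJ(t),\bQ)$ is contractible.
For $n\ge1$, the map to $Q$ underlying its center has fibers $\fib_q(z)^{*n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $E\equiv E_Q\circ g$.
As in Lemma~\ref{lem:unique}, first choose the underlying map $g^\sharp:B^\sharp\to Q$, and then discard the singleton consisting of $E^\sharp$ and its identification with $E_Q\circ g^\sharp$.
What remains is $g^\sharp$ and a unit for $E_Q\circ g^\sharp$.
Since paths in a $\Sigma$-type are pairs of paths, this is an element of
\[ \textstyle\prod_x\Null\bigl(T(g):T_\bB(x)\to T_\bQ(x)\bigr), \]
which is contractible by Lemma~\ref{lem:null}(1).
This proves (1).

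For the center of contraction, $\sum_xT_\bB(x)$ is the pullback of $q$ and $g$, and $g^\sharp$ is the induced map out of the pushout.
So $g^\sharp$ is the join of the maps $q$ and $g$, whose fibers are the joins of their fibers \cite{join}.
Now (2) follows by induction.
\end{proof}

\begin{defn}
For $n\ge1$, a \textbf{compressed $n$-structure} on $X$ is an element $(t,\gamma):\Eq_{n+1}(X)$ together with a morphism $c:\bJ(t)^\gamma\to\bJ(t)$.
We write $\Comp_n(X)$ for the type of these.
\end{defn}

For a fixed numeral $n$ this is a finite amount of data: $n+1$ layers of coherence, and one morphism between finitely iterated pushouts.
We do not even ask that $c\circ j$ be idempotent.

\begin{thm}\label{thm:finite}
For every $n\ge1$, the type $\Retr_n(X)$ is a retract of $\Comp_n(X)$.
Hence it is the splitting of an idempotent on $\Comp_n(X)$.
\end{thm}
\begin{proof}
For an entire relation $\bB$, put
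\[ \textstyle\In(\bB)\defeq\sum_{\bL:\Quot(X)}\Hom(\bL,\bB),\qquad\Out(\bB)\defeq\sum_{\bQ:\Quot(X)}\Hom(\bB,\bQ). \]
Fix $(\bQ,g):\Out(\bB)$.
A relation with a morphism to $\bB$ is just a type $L$ with a map $s:L\to B$.
By Lemma~\ref{lem:effective}(2), it is effective if and only if $gs$ is an equivalence.
By univalence, then, $\In(\bB)$ is equivalent to the type of sections of $g:B\to Q$.
With Lemma~\ref{lem:join}(2), this gives
\[ \textstyle\Retr_n(X)\simeq\sum_{t:\Eq_n(X)}\In(\bJ(t))\times\Out(\bJ(t)). \]
So it suffices to show, for entire $\bB$, that $\In(\bB)\times\Out(\bB)$ is a retract of $\sum_\gamma\Hom(\bB^\gamma,\bB)$.

Given $(\bL,s)$ and $(\bQ,g)$, let $e:\bQ\to\bL$ be the inverse of the morphism $gs$.
Lemma~\ref{lem:join}(1) provides $\gamma$ and $g^\sharp:\bB^\gamma\to\bQ$ with $g^\sharp j=g$.
We set $c\defeq s\,e\,g^\sharp$.

Conversely, given $\gamma$ and $c$, let $f\defeq cj:\bB\to\bB$.
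Each $T(f)$ is null-homotopic, since $T(j)$ is.
By Lemma~\ref{lem:lim}, the limit of the iterates of $f$, with its $0$th projection, is an element of $\In(\bB)$.
By Lemma~\ref{lem:colim}, their colimit, with its $0$th inclusion, is an element of $\Out(\bB)$.

In the round trip we have $f=s\,e\,g$, so that $fs=s$ and $gf=g$ as morphisms.
The first equation gives a morphism from $\bL$ to the limit, over $\bB$.
The second gives a morphism from the colimit to $\bQ$, under $\bB$.
Both are morphisms between effective relations, hence equivalences.
By univalence they identify the two elements we have constructed with $(\bL,s)$ and $(\bQ,g)$.

Finally, any retraction induces a quasi-idempotent, whose splitting is equivalent to the given retract \cite[\S\S3 and 5]{idem}.
\end{proof}

\begin{rmk}
Comparing the limit and colimit of the iterates of a map is the idea behind Leinster's eventual image \cite{leinster}.
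Here the comparison map is automatically invertible.
This is why the round trip needs no higher path calculations: it can be checked on $\In(\bB)$ and $\Out(\bB)$ separately.
\end{rmk}

\section{A group structure that cannot be made finite}
\label{sec:not-finite}

Theorem~\ref{thm:finite} does not extend to all groupoids.
By Proposition~\ref{prop:small}(3), the reason must involve untruncated types.
We work in the $\infty$-topos of spaces, and we allow any finite list of operations and higher equations, not just those of our towers.

Recall that a (single-sorted, $\infty$-categorical) algebraic theory $\TT$ has a space $\TT(k)$ of $k$-ary operations for each $k\ge0$.
A $\TT$-structure on an object $G$ of an $\infty$-category with finite products is a map of theories $\TT\to\End(G)$, where $\End(G)(k)=\Map(G^k,G)$.
Call $\TT$ \textbf{finite} if it is built from the initial theory by finitely many cell attachments.
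A cell of arity $k$ and dimension $j$ is attached by a pushout along the map of free theories generated by $S^{j-1}\to D^j$ in arity $k$.
Thus $0$-cells are operations, $1$-cells are equations, and higher cells are coherences.

The proof of the next theorem uses Adams's observations on localized spheres \cite{adams}.

\begin{thm}\label{thm:not-finite}
Let $\TT$ be a finite theory such that every loop space admits a $\TT$-structure.
Then some space that is not a loop space admits a $\TT$-structure.
In particular, there is no finite $\TT$ for which the $\infty$-group structures on every $G$ are the splitting of an idempotent on its $\TT$-structures.
\end{thm}
\begin{proof}
Suppose that the cells of $\TT$ have arity at most $a$ and dimension at most $d$.
Choose a prime $p>3$ with $p\equiv2\pmod3$ and $2p+2\ge6a+d$.
Let $G$ be the $p$-local $5$-sphere; as a mapping telescope, it is a CW complex of dimension $6$.
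Let $\pi:G\to K\defeq K(\bZ_{(p)},5)$ be its $5$-truncation.
By Serre's theorem \cite{serre}, $\pi_i(G)=0$ for $5<i<2p+2$.
So the fibers of $\pi$ are $(2p+1)$-connected.

Regard $\pi$ as an object of the $\infty$-category of arrows.
There are maps of theories $\End(G)\leftarrow\End(\pi)\to\End(K)$.
In arity $k$, the second is a pullback of $\Map(G^k,G)\to\Map(G^k,K)$, so its fibers are $(2p+1-6k)$-connected.
The loop space $K$ has a $\TT$-structure.
By our choice of $p$, we can lift it to $\End(\pi)$ one cell at a time.
This gives a $\TT$-structure on $G$.

Now suppose that $G\simeq\Omega Q$ with $Q$ connected.
The Gysin sequence gives $H^*(Q;\mathbb{F}_p)=\mathbb{F}_p[x]$ with $x$ in degree $6$.
The Adem relations give $(P^1)^3x=6P^3x=6x^p\ne0$, so $P^1x\ne0$.
Therefore $6$ divides $2(p-1)$, contradicting $p\equiv2\pmod3$.

For the last claim, the section would give every loop space a $\TT$-structure, and the retraction would make every space with a $\TT$-structure into a loop space.
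\end{proof}

\section{Coherent idempotents do not embed}
\label{sec:embeddings}

Shulman also asked whether $\Idem(X)$ embeds in the type $\PIdem(X)$ of pre-idempotents $(f,I)$, or in the type $\QIdem(X)$ of quasi-idempotents \cite[\S10]{idem}.
He expected negative answers, and these can be read off from his descriptions of the fibers.
The fiber of $\Idem(X)\simeq\Retr(X)\to\PIdem(X)$ over $(f,I)$ consists of a retraction $(A,r,s,H)$, a homotopy $K:sr\sim f$, and identifications
\[ \ap_f(Kx)^{-1}\ct K(srx)^{-1}\ct\ap_s(H(rx))\ct Kx=I(x). \]

\begin{prop}
For $X\defeq K(\bZ,2)$, the map $\Idem(X)\to\PIdem(X)$ is not an embedding.
For $X\defeq K(\bZ,3)$, the map $\Idem(X)\to\QIdem(X)$ is not an embedding.
\end{prop}
\begin{proof}
For the first claim, let $f$ be constant at $x_0$, with $I(x)\defeq\refl$.
In any splitting of $f$ the type $A$ is contractible, so the fiber is
\[ \textstyle\sum_{y:X}\sum_{K:X\to(y=x_0)}\prod_x(Ky=Kx)\;\simeq\;\sum_{y:X}\sum_{k:y=x_0}(k=k)\;\simeq\;\Omega^2(X,x_0). \]
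For the first equivalence, introduce $k$ with an identification $k=Ky$, and contract $K$ together with the homotopy $\prod_x(k=Kx)$.
The result is $\bZ$, which is not a proposition.

For the second claim, take fibers over the pre-idempotent $(\id,\lambda x.\refl)$.
The fiber of $\Idem(X)$ is contractible, and that of $\QIdem(X)$ is $\prod_x\Omega^2(X,x)$ \cite[\S7]{idem}.
If the map between them were an embedding, then $\prod_x\Omega^3(X,x)$ would be contractible.
But this type is $\bZ$, since $X$ is simply connected.
\end{proof}

\section{Conclusions}
\label{sec:conclusions}

Groupoid objects are one of the basic infinitely coherent structures of higher category theory, and we have seen that ordinary homotopy type theory can define them, dimension by dimension, and prove them effective.
Coherent idempotents are the groupoids whose quotient map comes with a section.
They are the first in an infinite sequence of structures that can be recovered from finite data by splitting an idempotent, whereas general $\infty$-groups need the whole tower.

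Some natural questions remain.

\begin{oprob}
Which other Segal-type conditions cut out a uniformly definable subtype of the $n$-dimensional semisimplicial types?
For instance, for fixed $k\ge2$, what happens if we require unique fillers only for horns of dimension greater than $k$?
The family $DY\to Y$ is then no longer locally constant.
\end{oprob}

\begin{oprob}
Does the unital tower $\Eq_n(X)$ classify the Segal, right-invertible $n$-truncated \emph{simplicial} objects?
We expect so, but a proof along the lines of Theorem~\ref{thm:semisimplicial} would also have to keep track of latching objects.
\end{oprob}

\begin{oprob}
Coherent idempotents can be defined from function extensionality alone \cite[\S9]{idem}.
Can $\Gpd_\infty(X)$ be defined without pushouts?
\end{oprob}

\end{document}
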